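\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,fullpage}
\usepackage[OT2,T1]{fontenc}
\usepackage{hyperref}

\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathscr O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\pa}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\frf}{frac}
\DeclareMathOperator{\td}{tr.deg.}
\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\cores}{cor}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
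\numberwithin{equation}{section}

\title{Local-global principles for function fields over henselian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{Mathematics Subject Classification} (2020): 12G05, 13J15 (primary); 11E72, 14G12, 19D45 (secondary).}

\begin{document}

\begin{abstract}
We prove local-global principles for the Galois cohomology of function fields over henselian rings of arbitrary dimension, with arbitrary residue fields, and we show that the range of degrees is optimal. This extends results of Harbater, Krashen and Pirutka on curves over semi-global fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field with a family of completions $F_v$, and let $Y$ be a variety over $F$. One would like to know in which degrees the Galois cohomology of $F(Y)$ is detected by the fields $F_v(Y)$. Over a number field the relevant degree grows with the dimension of $Y$. It is two for $F$ itself, by the theorem of Albert-Brauer-Hasse-Noether; three for curves, by Kato \cite{Kato}; and $\dim Y+2$ in general, by Jannsen \cite{Jan}.

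Similar principles are known for two-dimensional schemes over henselian rings. Let $m$ be prime to the residue characteristic. If $F$ is semi-global, i.e.\ the function field of a curve over a complete discretely valued field $K$, then $H^n(F,\mu_m^{\otimes n-1})$ is detected by the divisorial valuations for all $n\ge2$. This is due to Harbater, Hartmann and Krashen \cite{HHK14} in equal characteristic, and to Parimala and Suresh in mixed characteristic (see \cite[Theorem~4.3, Corollary~4.4]{HKP}). Hu \cite{Hu} proved the analog for fraction fields of two-dimensional excellent henselian local domains of equal characteristic. In dimension three, Harbater, Krashen and Pirutka considered a curve $Y$ over a semi-global field $F$ and the map
\begin{equation}\label{lgmap}
H^n(F(Y),\mu_m^{\otimes n-1})\to\prod_v H^n(F_v(Y),\mu_m^{\otimes n-1}).
\end{equation}
They showed that it is injective for $n\ge3$ if $Y=\PP^1_F$, or if $K$ has finite residue field \cite[Theorems~5.2 and~5.5]{HKP}. The second case rests on theorems of Saito-Sato \cite{SS} and Kerz-Saito \cite{KS}. They also showed that injectivity fails for $Y=\PP^1_F$ and $n=2$.

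Here we allow the base ring, as well as the variety, to have any dimension. Let $A$ be an excellent henselian local domain, not a field, in which $m$ is invertible. Let $F$ be a finitely generated extension of its fraction field, let $Y$ be a geometrically integral $F$-variety, and put
\[N=\dim A+\td_AF+\dim Y.\]
Let $v$ range over the divisorial valuations of $F$ centered at the maximal ideal of $A$. We show in Theorem~\ref{main} that \eqref{lgmap} is injective for all $n\ge N$, whatever the residue field is. For example, the local-global principle holds in all degrees $n\ge r$ over every finite extension of $k((x_1,\dots,x_r))$. The bound is exact for each individual variety: if $1\le\dim Y\le N-2$, then \eqref{lgmap} fails to be injective whenever $2\le n<N$. When $A$ is a complete discrete valuation ring, this settles the case of all varieties over all semi-global fields (Corollary~\ref{semiglobal}).

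The injectivity is deduced from Theorem~\ref{general}, a local-global principle for a field containing an arbitrary henselian pair. There the ring need not be local or noetherian, the field need not be finitely generated, and $m$ may be divisible by the characteristic. The only hypothesis is a bound on the rational ranks of valuations. That theorem uses non-divisorial valuations as well, and we do not know whether they can be omitted when $m$ is not invertible in $A$. Finally, Theorem~\ref{twists} treats other coefficients. It covers all twists $\mu_m^{\otimes j}$ outside one case of Grunwald-Wang type, in which the principle can fail. For these twists, \cite{HHK14} and \cite{HKP} assume that $[F(\mu_m):F]$ is prime to $m$.

As in \cite{HHK14}, the proof starts from a Mayer-Vietoris sequence and the norm residue theorem. For a cover by two patches, these express a locally trivial class through products $\chi\cdot\{f_1,\dots,f_{n-1}\}$ in which the character $\chi$ is locally trivial. In dimension two one concludes by weak approximation. In higher dimension we instead use the entries $f_i$ to construct new covers, and we remove them from the symbol one at a time. This requires the symbol to be in general position, which we arrange by means of the Steinberg relation.

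Section~\ref{setup} fixes the definitions and gives examples of the rank hypothesis. Section~\ref{patches} proves the principle for two patches. In Section~\ref{excellent} we compare the valuations of $F$, the divisorial valuations of $F(Y)$, and arbitrary valuations. The main results are in Section~\ref{results}.

\section{Definitions and Basic Examples}\label{setup}

\subsection{Coefficients}
Fix an integer $m>1$. Over a field $L$ in which $m$ is invertible, put $\Z/m(q)=\mu_m^{\otimes q}$. If $L$ has characteristic $p$ and $m=m'p^k$ with $p\nmid m'$, put $\Z/m(q)=\mu_{m'}^{\otimes q}\oplus W_k\Omega^q_{\log}[-q]$, as in \cite{Kato}. For $n\ge1$ we write
\[H^n(L)=H^n(L,\Z/m(n-1)).\]
By the norm residue theorem \cite{Voe11} and the theorem of Bloch-Gabber-Kato \cite{BK}, the symbol map is an isomorphism
\begin{equation}\label{BK}
K_q^M(L)/m\simeq H^q(L,\Z/m(q)).
\end{equation}
The product of $\eta\in H^n(L)$ with a symbol is written $\eta\cdot\{f_1,\dots,f_q\}\in H^{n+q}(L)$.

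Let $\ell$ be a prime invertible in $L$. By \eqref{BK} the group $H^{n-1}(L,\Q_\ell/\Z_\ell(n-1))$ is divisible, and so
\begin{equation}\label{torsion}
H^n(L,\mu_{\ell^k}^{\otimes n-1})=H^n(L,\Q_\ell/\Z_\ell(n-1))[\ell^k].
\end{equation}
Hence, for any family of overfields, the local-global principle holds modulo $\ell^k$ if and only if it holds modulo $\ell$. This reduction is credited to Colliot-Th\'el\`ene in \cite[Corollary~4.4]{HKP}.

\subsection{Henselian pairs}
We use the following standard facts \cite[Tags 09XD, 0EM7]{Stacks}. Whether a pair $(A,I)$ is henselian depends only on $\sqrt I$, and it also depends only on $I$ as a ring without unit. The property passes to smaller ideals, to integral $A$-algebras (in particular to quotients), and to filtered colimits. If $J\subseteq I$ and the pairs $(A,J)$ and $(A/J,I/J)$ are henselian, then so is $(A,I)$. The henselization of a pair is a filtered colimit of \'etale algebras, and it commutes with integral base change.

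We also need \emph{proper base change for henselian pairs} (\cite{Gab}; see also \cite{Hub}): if $(A,I)$ is henselian, $X$ is proper over $A$, and $\mathscr F$ is a torsion \'etale sheaf on $X$, then $H^i(X,\mathscr F)\simeq H^i(X\times_AA/I,\mathscr F)$ for all $i$.

\subsection{Valuations}
Valuations are written additively, and may be trivial or of higher rank. For a valuation $w$ of a field $E$, we denote by $\OO_w$, $\kappa(w)$ and $E_w^h$ its valuation ring, residue field and henselization. We denote by $\rr(w)$ the rational rank of its value group. If $A\subseteq E$ is a subring and $I\subseteq A$ is an ideal, then $V(E/A,I)$ is the set of valuations of $E$ that are non-negative on $A$ and positive on $I$. This set is compact in the constructible topology, in which every condition $w(f)\ge0$ is open and closed.

For $n\ge1$, consider the following hypothesis on $(E,A,I)$.
\begin{itemize}
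\item[$(R_n)$] If $A\subseteq\OO_w\subsetneq\OO_{w'}\subsetneq\OO_v$ are valuation rings of $E$ and $I\OO_v=\OO_v$, then $\rr(v)\le n-2$.
\end{itemize}
It is preserved if $E$ is replaced by an algebraic extension, $A$ by a larger subring, and $I$ by an ideal generated by some of its elements.

\begin{example}\label{noetherian}
If every valuation of $E$ that is non-negative on $A$ has rational rank at most $n$, then $(R_n)$ holds for all $I$. Suppose that $A$ is noetherian. For a valuation $w$ centered at a prime $\pp$ of $A$, Abhyankar's inequality \cite{Abh} reads
\begin{equation}\label{abh}
\rr(w)+\td_{\kappa(\pp)}\kappa(w)\le\dim A_\pp+\td_AE.
\end{equation}
So $(R_n)$ holds for $n\ge\dim A+\td_AE$.
\end{example}

\begin{example}\label{rankone}
Let $A$ be a valuation ring of rank one, with maximal ideal $I$ and fraction field $K$. A valuation $v$ as in $(R_n)$ is trivial on $K$. Its residue field has a valuation ring of rank at least two that contains $A$, so it is transcendental over $K$. Hence $(R_n)$ holds for $n>\td_KE$, whatever the value group of $A$ is.
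\end{example}

\section{Fields covered by two patches}\label{patches}

Throughout this section, $A$ is a subring of a field $E$, and $t\in A$ is a nonzero element such that $(A,tA)$ is henselian. For an $A$-algebra $B$, we write $B^h$ for its henselization along $tB$. Given $x_1,\dots,x_k\in E$, we define the \emph{patch}
\[E\pa{x_1,\dots,x_k}=E\otimes_BB^h,\qquad B=A[x_1,\dots,x_k]\subseteq E.\]
This ring is a filtered union of finite \'etale $E$-algebras, and it may be zero. A cohomology class vanishes over it if and only if it vanishes over each of its residue fields. If $x$ is integral over $A[x']$, there is a homomorphism $E\pa x\to E\pa{x,x'}=E\pa{x'}$.

We say that $\eta\in H^n(E)$ is \emph{split by $(x,y)$} if it vanishes over $E\pa x$ and over $E\pa y$. Our aim is Proposition~\ref{two}, which says that such a class is zero if $xy=t$ and $(R_n)$ holds. We begin with a Mayer-Vietoris sequence like that of \cite{HHK14}. As in \cite{Hu}, proper base change takes the place of field patching.

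\begin{lemma}\label{MV}
Let $x,y\in E^\times$ satisfy $xy\in A$, and let $\eta\in H^{q+1}(E)$ be split by $(x,y)$.
\begin{enumerate}
\item[(a)] If $E\pa{x,y}=0$, then $\eta=0$.
\item[(b)] In general, $\eta$ is a sum of classes $\cores_{E'/E}(\chi\cdot\{f_1,\dots,f_q\})$, where $E'/E$ is a finite separable extension, $f_i\in E'^\times$, and $\chi\in H^1(E')$ is split by $(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X\subseteq\PP^1_A\times_A\PP^1_A$ be the scheme-theoretic image of the $E$-point $(x,y)$. Since $xy\in A$, it is covered by the open sets $U=\{x\ne\infty\}$ and $U'=\{y\ne\infty\}$. These are proper over $A[x]$ and $A[y]$ respectively, and $U\cap U'=\Spec A[x,y]$.

Let $E^s$ be a separable closure of $E$, and let $\mathscr F$ be the direct image of $\Z/m$ under $\Spec E^s\to X$. Then $H^0(X,\mathscr F)=\Z/m$ and $H^1(X,\mathscr F)=0$. By proper base change the same holds on $X_0$, where the subscript denotes reduction modulo $t$. Proper base change over $A[x]^h$ gives
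\[H^0(U_0,\mathscr F)=H^0(U\times_{A[x]}A[x]^h,\mathscr F)=H^0(E^s\otimes_EE\pa x,\Z/m)=:C_x.\]
We obtain $C_y$ and $C_{x,y}$ in the same way from $U'$ and $U\cap U'$. The cover $X_0=U_0\cup U'_0$ thus yields an exact sequence of discrete $\Gal(E^s/E)$-modules
\[0\to\Z/m\to C_x\oplus C_y\to C_{x,y}\to0.\]
Its terms are filtered colimits of permutation modules over $\Z/m$, so it stays exact on tensoring with any $\Z/m$-module. By Shapiro's lemma we get an exact sequence
\[H^q(E\pa{x,y},\Z/m(q))\xrightarrow{\ \delta\ }H^{q+1}(E)\to H^{q+1}(E\pa x)\times H^{q+1}(E\pa y).\]
This proves (a). The same Galois modules give the corresponding sequence over any finite \'etale $E$-algebra, so $\delta$ commutes with corestriction and with products by symbols.

Write $\eta=\delta(\beta)$. There is a finite \'etale subalgebra $E'\subseteq E\pa{x,y}$ such that $\beta$ comes from some $\beta'\in H^q(E',\Z/m(q))$. Multiplication makes $E\pa{x,y}$ a direct factor of $E'\pa{x,y}=E'\otimes_EE\pa{x,y}$. Let $e\in H^0(E'\pa{x,y},\Z/m)$ be the characteristic function of that factor. Then $\beta=\cores(e\cdot\beta')$, and so $\eta=\cores_{E'/E}(\delta(e)\cdot\beta')$. Now decompose $E'$ into fields and apply \eqref{BK} to $\beta'$.
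\end{proof}

The approximation step in the next proof follows Artin's argument on the Brauer group of a relative curve \cite[Section~3]{Gro}.

\begin{lemma}\label{norm}
If $g\in E^\times$ and $\eta\in H^n(E)$ is split by $(g,g^{-1})$, then $\eta\cdot\{g\}=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{MV}(b) and the projection formula, we may assume that $n=1$. Then $\eta$ is the class of a $\Z/m$-Galois algebra $L/E$, with generator $\sigma$. By the projection formula again, it suffices to show that $g$ is a norm from $L$.

Let $X$ and $X'$ be the relative normalizations of $\PP^1_A$ in $\Spec E$ and $\Spec L$, with respect to the map given by $g$. Thus $X$ is covered by two charts $\Spec B_\pm$, where $B_\pm$ is the integral closure of $A[g^{\pm1}]$ in $E$. Integral closure commutes with \'etale base change, and $L$ splits over $E\otimes_{B_\pm}B_\pm^h=E\pa{g^{\pm1}}$. So $X'$ becomes a trivial $\Z/m$-torsor over $B_+^h$ and over $B_-^h$; we fix trivializations. The two maps $\Spec B_\pm^h\to X$ are flat. They are jointly surjective, because every point of $X$ specializes to a point at which $t$ vanishes. By descent, $X'\to X$ is a $\Z/m$-torsor. Its fiber over $\Spec E$ is $\Spec L$.

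Let $D_+$ and $D_-$ be the divisors of zeros and poles of $g$ on $X$. They are integral over $A$, hence henselian along $t$. So $D_\pm\to X$ factors through $\Spec B_\pm^h$, and the first sheet of the trivialization lifts $D_\pm$ to a Cartier divisor $D'_\pm$ on $X'$. The norm of $\mathscr L=\OO_{X'}(D'_--D'_+)$ is $\OO_X(D_--D_+)$, which is freely generated by $g$.

Let $R=R_{X'/X}\mathbb G_m$, and let $S\subseteq R$ be the norm one torus. The generators of $\mathscr L$ with norm $g$ form an $S$-torsor $P$ on $X$. It has the point $(g,1,\dots,1)$ over each of the rings $B_\pm^h$. We claim that $P$ is induced from an $R$-torsor by the homomorphism $R\to S$, $z\mapsto z/\sigma(z)$. By Hilbert's Theorem~90, the claim implies that $P(E)\ne\emptyset$; i.e., that $g$ is a norm.

To prove the claim, we use only that $X$ is integral over $\PP^1_A$, and that $X'$ and $P$ are trivial modulo $t$ on both charts. The scheme $X$ is a filtered limit of finite, finitely presented $\PP^1_A$-schemes, and $A$ is a filtered colimit of henselizations of finitely generated rings. Our data descend to a finite stage. So we may assume that $A$ is such a henselization and that $X$ is finite over $\PP^1_A$.

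Since $X'$ and $P$ are smooth over $X$, their trivializations lift to the $t$-adic completions of the two affine charts. On the overlap of these formal charts $X'$ is split, so $R\to S$ has a section there. Hence the transition function of $P$ lifts to $R$. This proves the claim on the formal completion of $X$.

An $R$-torsor is a line bundle on $X'$, and an $S$-torsor is a line bundle on $X'$ with a trivialization of its norm. So Grothendieck's existence theorem gives the claim after base change to the completion $\widehat A$, and hence after base change to some finitely generated $A$-subalgebra of $\widehat A$. By Artin-Popescu approximation \cite[Tag 0AH5]{Stacks}, a finite system of polynomial equations over $A$ that is solvable in $\widehat A$ is solvable in $A$. This subalgebra therefore admits an $A$-homomorphism to $A$, and the claim follows by pulling back.
\end{proof}

From now on we consider pairs $(x,y)$ with $xy=t$. The overlap of the two patches then corresponds to the set of valuations
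\[W(x,y)=\{w\in V(E/A,tA): 0\le w(x)\le w(t)\}.\]
Let $\eta$ be split by such a pair. As $y\in A[x^{-1}]$ and $x\in A[y^{-1}]$, it is also split by $(x,x^{-1})$ and by $(y,y^{-1})$. So Lemma~\ref{norm} gives
\begin{equation}\label{kills}
\eta\cdot\{x\}=\eta\cdot\{y\}=\eta\cdot\{t\}=0.
\end{equation}
We can also shrink the overlap. For integers $0\le a<b$, put
\[x_{a,b}=x^b/t^a,\qquad y_{a,b}=y^b/t^{b-a-1}.\]
Then $x_{a,b}y_{a,b}=t$. Moreover $x$ is integral over $A[x_{a,b}]$ and $y$ is integral over $A[y_{a,b}]$. So $\eta$ is split by $(x_{a,b},y_{a,b})$, and
\begin{equation}\label{shrink}
W(x_{a,b},y_{a,b})=\{w\in W(x,y): a\,w(t)\le b\,w(x)\le(a+1)w(t)\}.
\end{equation}

Let $W\subseteq V(E/A,tA)$. Call a tuple $(f_1,\dots,f_q)$ in $E^\times$ \emph{admissible on $W$} if there is an integer $C\ge0$ such that each $w\in W$ satisfies $|w(f_i)|\le C\,w(t)$ for at least one $i$. For $q=0$ this means that $W$ is empty. In the next proof we multiply a function by a high power of a coordinate, a device familiar from Voevodsky's cancellation theorem \cite{Voe10}.

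\begin{lemma}\label{admissible}
Let $xy=t$, and let $\eta\in H^n(E)$ be split by $(x,y)$. If $(f_1,\dots,f_q)$ is admissible on $W(x,y)$, then $\eta\cdot\{f_1,\dots,f_q\}=0$.
\end{lemma}

\begin{proof}
We use induction on $q$, for all $E$, $A$, $x$, $y$ at once. If $q=0$, then $W(x,y)$ is empty, so $t$ is a unit in $A[x,y]$. Thus $E\pa{x,y}=0$, and Lemma~\ref{MV}(a) applies.

Let $q\ge1$, and let $C$ be as in the definition of admissibility. Put
\[b=2C+4,\qquad g=f_q\,x^b/t^{C+2},\qquad \eta'=\eta\cdot\{f_1,\dots,f_{q-1}\}.\]
By \eqref{kills} we have $\eta'\cdot\{f_q\}=\eta'\cdot\{g\}$. So by Lemma~\ref{norm}, it suffices to show that $\eta'$ is split by $(g,g^{-1})$.

Let $L$ be a residue field of $E\pa g$, and let $B$ be the image of $A[g]^h$ in $L$. The pair $(B,tB)$ is henselian, and $\eta_L$ is split by $(x_{0,b},y_{0,b})$ relative to $B$. Let $w$ be a valuation of $L$ in the corresponding overlap. Then $w(g)\ge0$ since $g\in B$, and $b\,w(x)\le w(t)$ by \eqref{shrink}. Hence $w(f_q)\ge(C+1)w(t)$. But $w|_E$ lies in $W(x,y)$, so $|w(f_i)|\le C\,w(t)$ for some $i<q$. Thus $(f_1,\dots,f_{q-1})$ is admissible on this overlap, and $\eta'_L=0$ by induction.

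For a residue field $L$ of $E\pa{g^{-1}}$, use the pair $(x_{b-1,b},y_{b-1,b})$ instead. On its overlap we have $w(g)\le0$ and $b\,w(x)\ge(2C+3)w(t)$. Hence $w(f_q)\le-(C+1)w(t)$, and again $\eta'_L=0$ by induction.
\end{proof}

The next lemma moves a symbol into admissible position. The relation \eqref{manin} below corresponds to the subdivision of a cone, as in \cite{SV}. Moving by subdivisions goes back to Bloch \cite{Blo}, and the algorithm is of the kind used to principalize monomial ideals \cite{Gow}. For $c\in\Z^q$ we write $u^c=\prod u_i^{c_i}$.

\begin{lemma}\label{moving}
Let $u_1,\dots,u_q\in E^\times$ and $W\subseteq V(E/A,tA)$. Suppose there are a finite set $\Sigma\subseteq\Z^q$ and an integer $C\ge 0$ such that each $w\in W$ satisfies
\[0<|w(u^c)|\le C\,w(t)\quad\text{for some }c\in\Sigma.\]
Then $\{-u_1,\dots,-u_q\}\in K_q^M(E)$ is an integer linear combination of symbols of tuples that are admissible on $W$.
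\end{lemma}

\begin{proof}
If $q=0$, then $W$ is empty and there is nothing to prove. A tuple containing $-1$ is admissible, so we may assume that no $u_i$ equals $1$. We have $-u_i=(1-u_i)/(1-u_i^{-1})$, and the hypothesis is preserved if we invert $u_i$ and change the sign of $c_i$. It is therefore enough to prove the conclusion for
\[[u]:=\{1-u_1,\dots,1-u_q\}.\]

Let $i\ne j$. If $u_i=u_j$, we are done by the relation $\{a,a\}=\{a,-1\}$. Otherwise, let $u'$ be obtained from $u$ by replacing $u_i$ with $u_i/u_j$, and let $u''$ be obtained by replacing $u_j$ with $u_j/u_i$. Then
\begin{equation}\label{manin}
[u]=[u']+[u''].
\end{equation}
Indeed, with $a=1-u_i$ and $b=1-u_j$, the Steinberg relation gives
\begin{align*}
\{1-u_i/u_j,\,b\}+\{a,\,1-u_j/u_i\}&=\{a-b,\,b\}+\{a,\,b-a\}\\
&=\{1-a/b,\,b\}+\{a,\,1-a/b\}+\{a,b\}=\{a,b\}.
\end{align*}
The tuple $u'$ satisfies the hypothesis of the lemma if, in each $c\in\Sigma$, we replace $c_j$ by $c_i+c_j$. For $u''$ we replace $c_i$ by $c_i+c_j$.

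Call a vector \emph{mixed} if it has both a positive and a negative entry. A vector that is not mixed remains so under these two operations. If $c\in\Sigma$ is mixed, choose $i$ and $j$ so that $c_i$ is its largest entry and $c_j$ its smallest. Then $c_j<c_i+c_j<c_i$. So each operation either lowers $\max c-\min c$, or preserves it and lowers the number of entries equal to $\max c$ or $\min c$. Treating the vectors of $\Sigma$ one after another, we reduce in finitely many steps to the case in which none is mixed.

In that case $(1-u_1,\dots,1-u_q)$ is admissible. To see this, let $w\in W$. If $w(u_i)>0$ for some $i$, then $w(1-u_i)=0$. Otherwise all $w(u_i)\le0$. Choose $c\in\Sigma$ as in the hypothesis. The nonzero terms of $w(u^c)=\sum c_iw(u_i)$ all have the same sign, and there is at least one of them. For such a term we get $-C\,w(t)\le w(u_i)<0$, and $w(1-u_i)=w(u_i)$.
\end{proof}

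\begin{prop}\label{two}
Suppose that $(E,A,tA)$ satisfies $(R_n)$, and let $x,y\in E$ satisfy $xy=t$. Then the map
\[H^n(E)\to H^n(E\pa x)\times H^n(E\pa y)\]
is injective.
\end{prop}

\begin{proof}
Put $q=n-1$. Since $(R_n)$ passes to finite extensions, Lemma~\ref{MV}(b) reduces us to showing that $\chi\cdot\{f_1,\dots,f_q\}=0$ whenever $\chi\in H^1(E)$ is split by $(x,y)$ and $f_i\in E^\times$.

For $j\ge1$ let
\[W_j=\{w\in V(E/A,tA): 0<j\,w(x)\le w(t)\}.\]
These sets are compact, and they decrease with $j$. Let $w$ lie in all of them. Then the convex subgroups generated by $w(x)$ and by $w(t)$ are nonzero and distinct. They define coarsenings $\OO_w\subsetneq\OO_{w'}\subsetneq\OO_v$ with $v(t)=0$. By $(R_n)$ we have $\rr(v)<q$, so $v(f^c)=0$ for some nonzero $c\in\Z^q$. This means that $|w(f^c)|\le C\,w(t)$ for some integer $C$, which is an open condition on $w$.

By compactness, there are integers $j$ and $C$ and a finite set $\Sigma$ of nonzero vectors such that each $w\in W_j$ satisfies $|w(f^c)|\le C\,w(t)$ for some $c\in\Sigma$. Choose $\gamma\in\Z^q$ with $|\sum c_i\gamma_i|>C$ for all $c\in\Sigma$, and put $u_i=-t^{\gamma_i}f_i$. Then $u$ satisfies the hypothesis of Lemma~\ref{moving} on $W_j$, with a larger constant. So $\{-u_1,\dots,-u_q\}$ is a combination of symbols of tuples that are admissible on $W_j$.

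Now $\chi$ is split by $(x_{1,2j},y_{1,2j})$, and the overlap of this pair is contained in $W_j$ by \eqref{shrink}. By \eqref{kills} and Lemma~\ref{admissible},
\[\chi\cdot\{f_1,\dots,f_q\}=\chi\cdot\{-u_1,\dots,-u_q\}=0.\qedhere\]
\end{proof}

\section{Function fields over excellent rings}\label{excellent}

We now compare local triviality with respect to several sets of valuations. The henselian property plays no role in this section.

\begin{notation}\label{notn}
Let $A$ be an excellent domain in which $m$ is invertible, and let $I\subseteq A$ be a nonzero ideal. Let $E$ be a finitely generated extension of $\frf(A)$. A discrete valuation of $E$ is \emph{divisorial} if it is defined by a codimension one point of a normal $A$-scheme of finite type with function field $E$. We write $\Omega_E$ for the set of divisorial valuations in $V(E/A,I)$, and $E_u$ for the completion at $u\in\Omega_E$. Put
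\[\Sha^n_E(E)=\ker\Big[H^n(E)\to\prod_{u\in\Omega_E}H^n(E_u)\Big].\]
If $E=F(Y)$, where $F$ is finitely generated over $\frf(A)$ and $Y$ is a geometrically integral $F$-variety, we also put
\[\Sha^n_F(E)=\ker\Big[H^n(E)\to\prod_{v\in\Omega_F}H^n(F_v(Y))\Big].\]
\end{notation}

For a semi-global field $F$ over $K$, we take $A=\OO_K$ and let $I$ be its maximal ideal. The set of valuations used in \cite{HKP} is larger than our $\Omega_F$, since it also contains the divisorial valuations that are trivial on $K$. So the obstruction groups of that paper are subgroups of ours. For the first assertion below, compare \cite[Lemma~4.5]{HKP}.

\begin{lemma}\label{restrict}
Let $F\subseteq E$ be finitely generated extensions of $\frf(A)$, and let $u\in\Omega_E$. Then $v=u|_F$ lies in $\Omega_F$. If $E=F(Y)$ as above, then $F_v(Y)$ embeds in $E_u$ over $E$. In particular, $\Sha^n_F(E)\subseteq\Sha^n_E(E)$.
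\end{lemma}

\begin{proof}
By \eqref{abh}, a nontrivial valuation of $E$ centered at $\pp\subset A$ has residual transcendence degree at most $\dim A_\pp+\td_AE-1$ over $\kappa(\pp)$. By the dimension formula, equality holds if the valuation is divisorial. Conversely, if equality holds, take a normal affine model that is contained in the valuation ring and contains lifts of a residual transcendence basis. The center on this model has codimension one, so the valuation is divisorial.

Put $d=\td_FE$. The valuation $v$ is nontrivial because $I\ne0$, and $\td_{\kappa(v)}\kappa(u)\le d$. By the criterion above, $v$ is divisorial and this inequality is an equality. Hence $E$ contains $d$ elements that are algebraically independent over $F_v$ inside $E_u$. So the point $\Spec E_u\to Y_{F_v}$ is the generic point.
\end{proof}

The next lemma extends the computation of Parimala and Suresh in \cite[Lemma~4.2]{HKP} to any dimension.

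\begin{lemma}\label{snc}
Let $R$ be a regular local ring in which $m$ is invertible, with regular parameters $x_1,\dots,x_r$, where $r\ge1$. Let $\alpha\in H^n(\frf(R),\mu_m^{\otimes n})$ be a sum of symbols whose entries are units in $R[1/(x_1\cdots x_r)]$. If $\alpha$ vanishes over the completion of $\frf(R)$ at the order valuation of the maximal ideal, then it vanishes over the fraction field of the henselization of the local ring $R$.
\end{lemma}

\begin{proof}
Let $k$ be the residue field of $R$. Put $y_1=x_1$ and $y_i=x_i/x_1$ for $i>1$. Expanding the symbols gives $\alpha=\sum_J\alpha_J\cdot\{y_J\}$, where $J\subseteq\{1,\dots,r\}$, the class $\{y_J\}$ is the symbol of the $y_i$ with $i\in J$, and $\alpha_J$ lies in the \'etale cohomology of $R$. The completion in question has uniformizer $y_1$, and its residue field is the rational function field $k(y_2,\dots,y_r)$. Taking residues and specializations, first at $y_1$ and then at $y_2,\dots,y_r$, shows that every $\alpha_J$ vanishes over $k$. Hence every $\alpha_J$ vanishes over the henselization of $R$.
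\end{proof}

In place of resolution of singularities we use Gabber's local uniformization theorem \cite[Introduction and Expos\'e~IX]{ILO}. It concerns a quasi-excellent noetherian scheme $X$, a nowhere dense closed subset $Z$, and a prime $\ell$ invertible on $X$. It provides a finite family $X_i\to X$, covering for the topology of $\ell'$-alterations, such that each $X_i$ is regular and connected and the preimage of $Z$ is the support of a strict normal crossings divisor. This topology is defined on reduced $X$-schemes of finite type that are maximally dominant and generically finite. It is generated by Nisnevich coverings and by proper surjective maps whose generic residue degree is prime to $\ell$.

\begin{prop}\label{compare}
In Notation~\ref{notn}, let $m=\ell$ be prime and let $\alpha\in\Sha^n_E(E)$. Then $\alpha$ vanishes over $E_w^h$ for every $w\in V(E/A,I)$.
\end{prop}

\begin{proof}
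By Lemma~\ref{restrict} and restriction-corestriction, we may assume that $\mu_\ell\subset E$. Then $\alpha$ is a sum of symbols, by \eqref{BK}. Choose a finitely generated $A$-algebra $B\subseteq\OO_w$ with fraction field $E$, and a proper closed subset $Z$ of $X=\Spec B$ outside which the entries of these symbols are units. Let $X_i\to X$ be the family given by Gabber's theorem.

Let $L$ be the fixed field, in an algebraic closure of $E_w^h$, of a pro-$\ell$ Sylow subgroup of the absolute Galois group. Its valuation ring $\OO_L$ is henselian, so $\OO_L$-points lift along Nisnevich coverings. The field $L$ has no nontrivial extension of degree prime to $\ell$. So by the valuative criterion, $\OO_L$-points that dominate $X$ also lift along proper surjective maps of generic degree prime to $\ell$. Hence $\Spec\OO_L\to X$ lifts to some $X_i$.

Let $R\subseteq\OO_L$ be the local ring of $X_i$ at the image of the closed point. It is regular, its fraction field $E'$ is finite over $E$, and its maximal ideal contains $I$. So its order valuation lies in $\Omega_{E'}$, and $\alpha$ vanishes over the corresponding completion by Lemma~\ref{restrict}. The henselization of $R$ embeds in $\OO_L$, so Lemma~\ref{snc} gives $\alpha_L=0$. All finite subextensions of $L/E_w^h$ have degree prime to $\ell$, and so $\alpha$ vanishes over $E_w^h$.
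\end{proof}

\section{Local-Global Principles in Any Dimension}\label{results}

\subsection{Local-global principles with respect to arbitrary valuations}

We first pass from two patches to valuations. In this subsection $m$ is arbitrary.

\begin{thm}\label{general}
Let $(A,I)$ be a henselian pair, let $E$ be a field containing $A$, and let $n\ge1$ be such that $(R_n)$ holds. Then for every $m$ the map
\[H^n(E,\Z/m(n-1))\to\prod_{w\in V(E/A,I)}H^n(E_w^h,\Z/m(n-1))\]
is injective. In particular, this is so if $A$ is noetherian and $n\ge\dim A+\td_AE$.
\end{thm}

\begin{proof}
Let $\alpha\in H^n(E)$ be nonzero. Assume first that $I=tA$ with $t\ne0$. Consider the pairs $(L,B)$ in which $E\subseteq L\subseteq E^s$ is a field with $\alpha_L\ne0$, and $A\subseteq B\subseteq L$ is a ring such that $(B,tB)$ is henselian. Both conditions pass to unions of chains, so by Zorn's lemma there is a maximal pair $(L,B)$. By maximality, $B$ is integrally closed in $L$.

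Let $x,y\in L$ satisfy $xy=t$. By Proposition~\ref{two}, applied to $B\subseteq L$, the class $\alpha$ is nonzero over some residue field $L'$ of $L\pa x$ or of $L\pa y$. Embed $L'$ in $E^s$ over $L$, and let $B'\subseteq L'$ be the image of $B[x]^h$ or of $B[y]^h$ accordingly. By maximality, $(L',B')=(L,B)$. We conclude that
\begin{equation}\label{dichotomy}
x\in B\quad\text{or}\quad t/x\in B,\qquad\text{for every }x\in L^\times.
\end{equation}

Since $t$ is not a unit in $B$, there is a valuation ring $\OO\supseteq B$ of $L$ whose maximal ideal $\mathfrak n$ contains $t$. After localizing $\OO$, we may assume that $\mathfrak n=\sqrt{t\OO}$. Let $0\ne z\in\mathfrak n$, and choose $k$ with $z^k\in t^3\OO$. Then $t^2/z^k\notin\OO$, so $z^k/t\in B$ by \eqref{dichotomy}. As $B$ is integrally closed, $z$ lies in $B$, and indeed in $\sqrt{tB}$. Thus $\mathfrak n$ is an ideal of $B$ contained in $\sqrt{tB}$. Hence $(B,\mathfrak n)$ is henselian, and therefore so is $(\OO,\mathfrak n)$. The valuation $w$ with ring $\OO\cap E$ lies in $V(E/A,tA)$, and $E_w^h$ embeds in $L$. So $\alpha$ is nonzero over $E_w^h$.

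Now let $I$ be arbitrary. Let $v$ be a valuation of $E$, non-negative on $A$, such that $\alpha$ is nonzero over $E_v^h$; the trivial valuation is one. Suppose that $v\notin V(E/A,I)$, and pick $t\in I$ with $v(t)=0$. Let $\mathfrak n$ be the maximal ideal of the valuation ring of $E_v^h$, and put $A'=A+\mathfrak n$. Then $\mathfrak n\subseteq tA'$, the pair $(A',\mathfrak n)$ is henselian, and $A'/\mathfrak n$ is a quotient of $A$. So $(A',tA')$ is henselian.

The first case, applied to $A'\subseteq E_v^h$, gives a valuation that is positive on $tA'$ and over whose henselization $\alpha$ is nonzero. Let $v'$ be its restriction to $E$. Since the new valuation is positive on $\mathfrak n$ and on $t$, we have $A\subseteq\OO_{v'}\subsetneq\OO_v$. We may now repeat the argument with $v'$ in place of $v$. The rank increases at each step, so by $(R_n)$ the process terminates. It does so at a valuation in $V(E/A,I)$.

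The last assertion follows from Example~\ref{noetherian}.
\end{proof}

\subsection{Local-global principles with respect to divisorial valuations}

We return to Notation~\ref{notn}. The following lemma will supply locally trivial classes in low degrees.

\begin{lemma}\label{flag}
Let $A$ be local, with maximal ideal $\mm\ne0$. Let $F$ be finitely generated over $\frf(A)$, and suppose that $r=\dim A+\td_AF\ge2$. Then there exist
\begin{itemize}
\item elements $a,b\in F$ with $ab\in\mm$;
\item a valuation $\nu$ of $F$, non-negative on $A$, with lexicographically ordered value group $\Z^{r-2}$, for which $1-a$ and $1-b$ are units;
\item discrete valuations $\nu_1,\nu_2$ of $\kappa(\nu)$, non-negative on the image of $A$, such that
\[\nu_1(1-\bar a)>0=\nu_1(1-\bar b),\qquad\nu_2(1-\bar b)>0=\nu_2(1-\bar a).\]
\end{itemize}
\end{lemma}

\begin{proof}
The assertion passes to finite extensions of $F$. So we may assume that $F=\frf(A)(z_1,\dots,z_{r-s})$, where $s=\dim A$. Choose a chain of primes $0=\pp_0\subsetneq\dots\subsetneq\pp_s=\mm$. By successive normalizations we obtain, for each $i$, a valuation $w_i$ of $\frf(A)$ centered at $\pp_i$, with value group $\Z^i$ and with residue field finite over $\kappa(\pp_i)$.

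If $r>s$, let $\nu$ be the composite of the $z_j$-adic valuations for $j\ge2$ with the Gauss extension of $w_{s-1}$ to $\frf(A)(z_1)$. Pick $t\in\mm\smallsetminus\pp_{s-1}$, and put $a=z_1$ and $b=t/z_1$. Let $\nu_1$ and $\nu_2$ be the orders of vanishing at $z_1=1$ and at $z_1=\bar t$.

If $r=s$, let $\nu=w_{s-2}$. Choose $x,y\in\mm$ giving a system of parameters of $\bar A=A/\pp_{s-2}$, and put $a=x^2/y$ and $b=y^2/x$. Any two of $x$, $y$, $y-x^2$, $x-y^2$ form a system of parameters of $\bar A$. So we may take $\nu_1$ and $\nu_2$ above height one primes of $\bar A$ that contain $y-x^2$ and $x-y^2$ respectively.
\end{proof}

\begin{thm}\label{main}
Let $A$ be an excellent domain that is henselian along an ideal $I\ne0$, and let $m>1$ be invertible in $A$. Let $F$ be a finitely generated extension of $\frf(A)$, and put $r=\dim A+\td_AF$. Let $E=F(Y)$, where $Y$ is a geometrically integral $F$-variety of dimension $d\ge0$.
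\begin{enumerate}
\item[(a)] For all $n\ge r+d$, we have $\Sha^n_F(E)=\Sha^n_E(E)=0$.
\item[(b)] Suppose that $A$ is local with maximal ideal $I$, that $r\ge2$, and that $d\ge1$. Then $\Sha^n_F(E)$ and $\Sha^n_E(E)$ are nonzero whenever $2\le n<r+d$.
\end{enumerate}
\end{thm}

\begin{proof}
For (a), we may assume by \eqref{torsion} that $m$ is prime. Then $\Sha^n_E(E)=0$ by Proposition~\ref{compare} and Theorem~\ref{general}, and this group contains $\Sha^n_F(E)$ by Lemma~\ref{restrict}.

For (b), it suffices to treat $\Sha^n_F(E)$. After shrinking $Y$, we may assume that it is finite \'etale, of some degree $e$, over an open set $U\subseteq\mathbb A^d_F$. Take $a,b,\nu,\nu_1,\nu_2$ as in Lemma~\ref{flag}, with $\nu_1$ and $\nu_2$ normalized. Put $e_1=\nu_1(1-\bar a)$ and $e_2=\nu_2(1-\bar b)$. By \eqref{torsion}, we may replace $m$ by a power of one of its prime factors, and so assume that $m>ee_1e_2$. Let
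\[F'=F\big(\mu_m,\sqrt[m]{(1-a)(1-b)}\big),\]
and let $\chi\in H^1(F',\Z/m)\simeq F'^\times/F'^{\times m}$ be the class of $1-a$. Every $w\in V(F'/A,I)$ is positive on $a$ or on $b$. So one of $1-a$ and $1-b$ is an $m$-th power in the henselization at $w$, and hence both are. Thus $\chi$ vanishes over all these henselizations.

Let $g_1,\dots,g_{r-2}\in F$ be successive uniformizers for $\nu$, and put $\theta=\chi\cdot\{g_1,\dots,g_{r-2}\}$. We claim that $\theta$ has order greater than $e$. The valuation $\nu$ is unramified in $F'$, with residue field
\[\kappa'=\kappa(\nu)\big(\mu_m,\sqrt[m]{(1-\bar a)(1-\bar b)}\big).\]
Up to sign, the iterated residue of $\theta$ is the class of $1-\bar a$ in $\kappa'^\times/\kappa'^{\times m}$. Suppose that $j\theta=0$, with $j>0$. By Kummer theory there is an $i$ such that $(1-\bar a)^{j-i}(1-\bar b)^{-i}$ is an $m$-th power in $\kappa(\nu)(\mu_m)$. Since $\nu_1$ and $\nu_2$ are unramified in that field, $m$ divides $(j-i)e_1$ and $ie_2$. So $m$ divides $je_1e_2$, and $j>e$ as claimed.

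As $F$ is infinite and $F'/F$ is separable, $U$ has a closed point with residue field $F'$. Let $P\in Y$ lie above it, and put $L=\kappa(P)$. Then $[L:F']\le e$, so $\theta_L\ne0$ by restriction-corestriction. Let $f_1,\dots,f_d$ be regular parameters at $P$, and let $P'$ be the tautological $L$-point of $Y_L$ above $P$. By the Chinese remainder theorem, choose $h\in L(Y)$ congruent to $f_d$ modulo $\mm_{P'}^2$ and invertible at the other points of $Y_L$ above $P$. Put
\[\beta=\cores_{L(Y)/E}(\chi\cdot\{h\})\in H^2(E).\]
For each $v\in\Omega_F$, the class $\chi$ vanishes over $L\otimes_FF_v$. Hence $\beta\in\Sha^2_F(E)$.

Consider the class
\[\beta\cdot\{g_1,\dots,g_{r-2},f_1,\dots,f_{d-1}\}\in\Sha_F^{r+d-1}(E).\]
Let $C$ be the curve through $P$ defined locally by $f_1=\dots=f_{d-1}=0$. The function $h$ is invertible above the generic point of $C$. So $\beta$ extends over that point, and its value there is the corestriction of $\chi\cdot\{h|_{C_L}\}$. Now $h|_{C_L}$ is a uniformizer at $P'$ and a unit at the other points above $P$. Taking residues along $f_1,\dots,f_{d-1}$ and then at $P\in C$ therefore sends our class to $\pm\theta_L\ne0$. So this class is nonzero, and so is the product of $\beta$ with any initial segment of the symbol. This gives nonzero elements of $\Sha^n_F(E)$ for $2\le n\le r+d-1$.
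\end{proof}

\begin{cor}\label{semiglobal}
Let $F$ be a semi-global field over any complete discretely valued field $K$, and let $m>1$ be prime to the residue characteristic. Let $Y$ be a geometrically integral $F$-variety of dimension $d\ge1$, and let $n\ge2$. Then the map \eqref{lgmap}, with $v$ ranging over all divisorial valuations of $F$, is injective if and only if $n\ge d+2$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main} with $A=\OO_K$ and $r=2$. It remains to check that the classes constructed in (b) also vanish at a divisorial valuation $v$ that is trivial on $K$. The residue field of such a $v$ is finite over $K$. So $F_v$ is henselian for a composite valuation that is centered at the maximal ideal of $A$. Hence $\chi$ vanishes over $L\otimes_FF_v$ in this case too.
\end{proof}

\begin{rem}
Theorem~\ref{main}(a) applies to $A=k[[x_1,\dots,x_s]]$ and $A=\Z_p[[x_1,\dots,x_s]]$, and also to non-local rings such as $k[x_1,\dots,x_s][[t]]$. Theorem~\ref{general} covers the same rings when $m$ is not invertible. In that case we lack an analog of Proposition~\ref{compare}, and we have not proved that the divisorial valuations suffice.
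\end{rem}

\subsection{Local-global principles with other coefficients}

For a finite Galois module $\mu$ over $E$, define $\Sha^n_F(E,\mu)$ and $\Sha^n_E(E,\mu)$ as in Notation~\ref{notn}.

\begin{thm}\label{twists}
In the situation of Theorem~\ref{main}, let $n\ge r+d$. Let $\mu$ be a finite Galois module over $E$ that is killed by $m$. Suppose that the Galois group acts on each primary component of $\mu(1-n)$ through a finite group whose Sylow subgroups are cyclic. Then $\Sha^n_F(E,\mu)=\Sha^n_E(E,\mu)=0$.

In particular, let $2^k$ be the highest power of $2$ dividing $m$. Then the conclusion holds for $\mu=\mu_m^{\otimes j}$ whenever $E(\mu_{2^k})/E$ is cyclic or $j\not\equiv n\pmod 2$.
\end{thm}

\begin{proof}
We may assume that $\mu$ is $\ell$-primary. Let $G$ be the finite group acting on $M=\mu(1-n)$. Choose an exact sequence $0\to Q\to P\to M\to0$ in which $P$ is a permutation $G$-lattice and $P^H\to M^H$ is surjective for every subgroup $H$. Then $H^1(H,Q)=0$ for all $H$. Since the Sylow subgroups of $G$ are cyclic, a theorem of Endo and Miyata says that such a lattice $Q$ is a direct summand of a permutation lattice (\cite{EM}; see also \cite[Section~1]{CTS}).

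Tensoring with $D=\Q_\ell/\Z_\ell(n-1)$ gives an exact sequence
\[0\to\mu\to Q\otimes D\to P\otimes D\to0.\]
The group $H^{n-1}(E,P\otimes D)$ is divisible, by Shapiro's lemma and \eqref{BK}, so its image in $H^n(E,\mu)$ is zero. Hence $H^n(E,\mu)$ embeds in $H^n(E,Q\otimes D)$. The latter is a direct summand of a finite product $\prod H^n(E_i,D)$, with each $E_i/E$ finite and separable. By Lemma~\ref{restrict}, an element of $\Sha^n_E(E,\mu)$ has image in $H^n(E_i,D)$ that is trivial at all valuations in $\Omega_{E_i}$. This image is zero by Theorem~\ref{main}(a) and \eqref{torsion}. So $\Sha^n_E(E,\mu)$ vanishes, and with it the subgroup $\Sha^n_F(E,\mu)$.

For the last assertion, note that $(\Z/\ell^i)^\times$ is cyclic for odd $\ell$, and that the squares in $(\Z/2^k)^\times$ form a cyclic group.
\end{proof}

The remaining twists cannot be included in general, even for the projective line over a semi-global field. The example below combines Wang's counterexample to Grunwald's theorem with a loop in the closed fiber, in the manner of the examples for tori in \cite{CHHKPS}.

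\begin{example}\label{wang}
Let $k=\Q_2$, and let $F$ be the function field of the Tate curve with parameter $t^2$ over $k((t))$. We show that $\Sha^2_F(F,\Z/8)\ne0$. Multiplying by $\{z\}$ then gives $\Sha^3_F(F(z),\mu_8)\ne0$.

For a field $L\supseteq k$ and $\psi\in H^1(L,\Z/8)$, put $\rho(\psi)=\psi\cdot\{16\}\in\Br(L)$. At a discrete valuation trivial on $k$, with residue field $\kappa$, the residue of $\psi$ is a homomorphism of Galois modules $c:\mu_8\to\Z/8$ over $\kappa$. We have $c\cdot\{16\}=0$. Indeed, either $c$ factors through $\mu_4$, and $16$ is a fourth power; or $\mu_8\subset\kappa$, and $16$ is an eighth power. So $\rho(\psi)$ is unramified at every such valuation.

The minimal regular model of $F$ has a closed fiber made of two copies of $\PP^1_k$ that meet at two rational points. In the notation of \cite{HHK14}, this gives two patches $F_P$, two patches $F_U$, and four branch fields $F_\wp$, arranged in a cycle. By \cite[Section~3.1]{HHK14} there is an exact sequence
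\[\prod_\xi H^1(F_\xi,\Z/8)\to\prod_\wp H^1(F_\wp,\Z/8)\xrightarrow{\ \delta\ }H^2(F,\Z/8)\to\prod_\xi H^2(F_\xi,\Z/8),\]
where $\xi$ runs over the four patches. Every completion $F_v$ contains a patch \cite[Proposition~7.4]{HHK15}, so the image of $\delta$ lies in $\Sha^2_F(F,\Z/8)$.

If $\psi$ is defined over $F_P$, then $\rho(\psi)$ comes from $\Br(k)$, by purity for the complete regular local ring at $P$. If $\psi$ is defined over $F_U$, write it over the $t$-adic completion as $\psi'+c\cdot\{t\}$, with $\psi'$ lifted from $k(U)$. There $\rho(\psi)=\rho(\psi')$, and this comes from $\Br(\PP^1_k)=\Br(k)$. So in both cases $\rho(\psi)$ restricts to one and the same element of $\Br(k)$ on the two adjacent branches. Note also that $\Br(k)$ injects into each $\Br(F_\wp)$.

Let $\psi_0$ be an unramified character of $\Q_2$ of order $8$. If $\delta(\psi_0,0,0,0)$ were zero, then applying $\rho$ and summing around the cycle would give $\rho(\psi_0)=0$. But $\rho(\psi_0)\in\Br(\Q_2)$ has invariant $1/2$.
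\end{example}

\end{document}
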